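\documentclass{amsart}

\usepackage{amsmath, amssymb, amsthm, mathrsfs}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fct}[thm]{Fact}
\newtheorem{ques}[thm]{Question}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{stp}[thm]{Setup}
\numberwithin{equation}{section}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\sO}{\mathscr O}
\newcommand{\sA}{\mathscr A}
\newcommand{\sE}{\mathscr E}
\newcommand{\sL}{\mathscr L}
\newcommand{\sT}{\mathscr T}
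\newcommand{\cU}{\mathcal U}
\newcommand{\cY}{\mathcal Y}
\newcommand{\m}{\mathfrak m}
\newcommand{\eps}{\varepsilon}
\newcommand{\dif}{\mathrm d}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}

\begin{document}

\title[Non-Noetherian rings of differential operators]
{Non-Noetherian rings of differential operators \\ on terminal singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  Let $X$ be the affine cone over a smooth complete intersection of two quadrics, with
  $\dim X \ge 2$. We prove that the ring of differential operators on $X$ is not
  finitely generated, and that it is neither left nor right Noetherian. From dimension
  four on, $X$ is a factorial terminal isolated singularity. Thus Gorenstein rational
  singularities do not guarantee any of these finiteness properties.

  The same conclusion is obtained for rings of generalized theta functions. One of
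  these rings defines a quartic hypersurface in $\C^8$ with rational singularities.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Main results}

The ring $D(X)$ of differential operators on a smooth complex affine variety $X$ is a
finitely generated, Noetherian and simple $\C$-algebra. Bernstein, Gelfand and Gelfand
\cite{BGG72} discovered that all three properties fail for the cone over a smooth plane
cubic. That cone is not a rational singularity, which suggests the following question;
compare the introduction of \cite{LS89}.

\begin{ques}\label{ques:main}
  Let $X$ be a complex affine variety with Gorenstein rational singularities. Is $D(X)$
  finitely generated? Is it Noetherian? Is it simple?
\end{ques}

All three answers are positive for quotients of affine space by finite linear groups
\cite{Kan77, Lev81}, for affine toric varieties \cite{Mus87}, for quadric cones
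\cite{LSS88} and for the classical rings of invariants \cite{LS89}. Negative results for
cones over curves of higher genus are due to Vigu\'e \cite{Vig74}. The Gorenstein
hypothesis serves to exclude finite quotients of such cones, which may have rational
singularities. Building on work of Hsiao \cite{Hsi15}, Mallory \cite{Mal21} showed that
simplicity can fail for Gorenstein rational singularities. As far as we know, the
questions of finite generation and of the Noetherian property have remained open, even
in the larger class of klt singularities.

We answer both of them negatively. The examples are the first homogeneous complete
intersections beyond the quadric cones.

\begin{thm}[Differential operators on two quadrics]\label{thm:quadrics}
  Let $N \ge 4$, let $a_1, \dots, a_N \in \C$ be pairwise distinct, and set
  \[
    X = \Big\{ \sum x_i^2 = \sum a_i x_i^2 = 0 \Big\} \subset \C^N.
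  \]
  Write $D(X) = \bigoplus_{j \in \Z} D_j$ for the decomposition by degree, and $E$ for
  the Euler vector field. Then
  \begin{enumerate}
  \item\label{itm:neg} $D_j = 0$ for $j < 0$,
  \item\label{itm:zero} $D_0 = \C[E]$, and
  \item\label{itm:one} $D_1$ has infinite rank as a left $\C[E]$-module.
  \end{enumerate}
\end{thm}

Every smooth complete intersection of two quadrics has equations of this shape in
suitable coordinates. For $N = 4$ the variety $X$ is a cone over an elliptic curve, so
our interest lies in the case $N \ge 5$. Blowing up the vertex resolves $X$, and the
exceptional divisor has discrepancy $N - 5$. Hence the isolated complete intersection
singularity $0 \in X$ is canonical, in particular Gorenstein and rational, for
$N \ge 5$. For $N \ge 6$ it is terminal, and it is factorial by Grothendieck's theorem
on complete intersections that are regular in codimension three.

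The consequences of Theorem~\ref{thm:quadrics} depend only on the analytic type of the
singularity.

\begin{cor}[Failure of finiteness]\label{cor:local}
  Let $V$ be a complex affine variety having a point whose complete local ring is
  isomorphic to $\wh\sO_{X,0}$, with $X$ as in Theorem~\ref{thm:quadrics}. Then $D(V)$
  is not a finitely generated $\C$-algebra, and it contains an infinite strictly
  ascending chain of two-sided ideals. In particular, $D(V)$ is neither left nor right
  Noetherian.
\end{cor}

So both finiteness properties fail for an isolated Gorenstein canonical threefold
singularity, and for an isolated factorial terminal singularity in each dimension
$\ge 4$. Dimension three is the first one where this can happen for a klt cone, because
klt surface singularities are quotient singularities.

\subsection{Further results}

Our method applies to cones over moduli spaces of vector bundles as well. For a smooth
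projective curve $C$, let $SU_C(r)$ be the moduli space of semistable bundles of rank
$r$ with trivial determinant, and let $L$ be the ample generator of its Picard group.

\begin{thm}[Differential operators on generalized theta functions]\label{thm:theta}
  Assume that $C$ has genus $g \ge 3$ and that $r \ge 2$. Then the variety
  \[
    X = \Spec \bigoplus_{j \ge 0} H^0\big(SU_C(r), L^j\big)
  \]
  has Gorenstein rational singularities and satisfies
  {\rm(\ref{itm:neg})--(\ref{itm:one})} of Theorem~\ref{thm:quadrics}. The conclusion of
  Corollary~\ref{cor:local} holds for this $X$, too.
\end{thm}

If $C$ is non-hyperelliptic of genus three, then $|L|$ embeds $SU_C(2)$ into $\PP^7$ as
the Coble quartic \cite{NR87}. Question~\ref{ques:main} therefore has a negative answer
even for hypersurfaces.

\begin{cor}[A hypersurface example]
  The cone $X \subset \C^8$ over a Coble quartic has rational singularities, while
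  $D(X)$ is not finitely generated and is neither left nor right Noetherian. \qed
\end{cor}

The singularities of this hypersurface are not isolated. We do not know what happens for
the cone over a smooth cubic surface.

\subsection{Overview of proofs}

Let $X$ be the cone over $(Y, L)$. We prove two independent statements about $D(X)$.

Theorem~\ref{thm:nonpos} gives (\ref{itm:neg}) and (\ref{itm:zero}) whenever $T^*Y$ is
swept out by abelian varieties, up to subsets of codimension two. An unexpected operator
of degree zero would lift a non-zero vector field on an abelian variety to an ample line
bundle, and the first Chern class forbids this.

Theorem~\ref{thm:deg one} gives (\ref{itm:one}) whenever $X$ moves in a family that
carries a heat operator $\nabla$. The operator $\nabla$ differentiates with respect to
the parameters, so it does not act on $X$. However, if $P$ is an operator of degree one
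along the fibres, then for a suitable constant $c$ these derivatives cancel in
\[
  (E + c)\,[\nabla, P] - \nabla P.
\]
This is again an operator of degree one along the fibres, and its order has gone up by
two. Starting from a function and iterating, we obtain infinitely many independent
elements of $D_1$.

For two quadrics, both hypotheses are verified by hand in Section~\ref{sec:quadrics}.
For moduli spaces, they are deduced from results of Hitchin in Section~\ref{sec:theta}.

\subsection{Related work}

The passage from (\ref{itm:neg})--(\ref{itm:one}) to the failure of finiteness is the
argument of \cite{BGG72}. The link between operators of negative degree and bigness of
the tangent bundle is from \cite{Hsi15, Mal21}. Restricting symbols to the abelian fibres
of an integrable system is a technique of Hitchin \cite{Hit87, Hit90}, and part
(\ref{itm:zero}) is akin to the absence of global differential operators at non-critical
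level on moduli of bundles, see \cite{Fal93, BD}.

The abelian fibration on the cotangent bundle of an intersection of two quadrics was
studied by Beauville, Etesse, H\"oring, Liu and Voisin \cite{BEHLV24}. We derive what we
need about it, for all values of the $a_i$, from the theory of spectral curves
\cite{BNR89, Bea90}. Our heat operators are versions of Hitchin's connection
\cite{Hit90, vGdJ98} and of the Knizhnik--Zamolodchikov connection, with the level
replaced by $E$. The new ingredient is their use to produce differential operators on a
single cone.

\subsection{Notation and conventions}

Varieties are irreducible and defined over $\C$. Differential operators are $\C$-linear
and understood in the sense of Grothendieck. For the singularities of the minimal model
program, see \cite{Kol13}.

If $P$ is an operator of order $\le n$ on a smooth variety $U$, we regard its symbol
$\sigma_n(P)$ as a regular function on $T^*U$ which is homogeneous of degree $n$ on the
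fibres. On a graded ring $R$, the Euler vector field $E$ acts on $R_j$ as multiplication
by $j$. An operator $P$ has \emph{degree} $j$ if $[E, P] = jP$. This should not be
confused with its order.

\section{Operators of non-positive degree}

In this section we bound $D(X)$ from above. The following situation is assumed here and
in the next section.

\begin{stp}\label{stp:cone}
  Let $R = \bigoplus_{j \ge 0} R_j$ be a finitely generated normal graded domain with
  $R_0 = \C$, and let $X = \Spec R$. Let $Y \subset \Proj R$ be a smooth open subset of
  dimension $m \ge 1$, and $L$ a line bundle on $Y$, such that the part of
  $X \setminus \{0\}$ lying over $Y$ is the $\Gm$-bundle
  \[
    U = \Spec_Y \bigoplus_{j \in \Z} L^j.
  \]
  Assume that $X \setminus U$ has codimension at least two in $X$.
\end{stp}

By normality, $R = H^0(U, \sO_U)$, and $D(X) = \bigoplus D_j$ is the ring of global
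differential operators on $U$. Let $p \colon T^*Y \to Y$ be the projection. Set
\[
  \eps = \sigma_1(E) \qquad\text{and}\qquad Z = \{ \eps = 0 \} \subset T^*U.
\]
Then $Z = U \times_Y T^*Y$ is a smooth prime divisor, and the projection
$\rho \colon Z \to T^*Y$ is the $\Gm$-bundle associated with $p^*L$. The function $\eps$
is the Hamiltonian of the $\Gm$-action on $T^*U$, and the canonical symplectic forms
satisfy $\omega_{T^*U}|_Z = \rho^*\omega_{T^*Y}$.

\begin{dfn}
  An \emph{abelian leaf} is a locally closed subvariety $A^\circ \subset T^*Y$ which
  dominates $Y$ and which is isomorphic to the complement of a closed subset of
  codimension $\ge 2$ in an abelian variety $A$ of dimension $m$.
\end{dfn}

\begin{thm}[Operators of non-positive degree]\label{thm:nonpos}
  In Setup~\ref{stp:cone}, assume that the union of all abelian leaves is Zariski dense
  in $T^*Y$. Then $D_j = 0$ for $j < 0$, and $D_0 = \C[E]$.
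\end{thm}

We begin with two lemmas.

\begin{lem}[Properties of abelian leaves]\label{lem:leaf}
  An abelian leaf $A^\circ \subset T^*Y$ is Lagrangian, and $p^*L|_{A^\circ}$ extends to
  an ample line bundle $L_A$ on $A$.
\end{lem}

\begin{proof}
  The restriction of the tautological $1$-form of $T^*Y$ to $A^\circ$ extends to a
  regular $1$-form on $A$, so it is closed. As $\dim A = m$, this proves the first claim.

  Line bundles on $A^\circ$ and their sections extend uniquely to $A$. For suitable $d$,
  the space $R_d \subset H^0(Y, L^d)$ embeds $Y$ into a projective space. Since
  $A^\circ \to Y$ is generically finite, it follows that $L_A$ is big. A big line bundle
  on an abelian variety is ample.
\end{proof}

\begin{lem}[Invariant functions]\label{lem:invariant}
  Under the assumption of Theorem~\ref{thm:nonpos}, let $F$ be a regular function on
  $T^*U$ of weight $j \le 0$ for the $\Gm$-action. Then $F|_Z$ is zero if $j < 0$, and
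  constant if $j = 0$.
\end{lem}

\begin{proof}
  The restriction $F|_Z$ corresponds to a section $f \in H^0(T^*Y, p^*L^j)$. If $j < 0$,
  then $f$ vanishes on every abelian leaf by Lemma~\ref{lem:leaf}, and so $f = 0$.

  Let $j = 0$, and denote by $v_F$ and $v_f$ the Hamiltonian vector fields of $F$ and
  $f$. Because $F$ is invariant, $v_F$ is invariant and annihilates $\eps$. In particular
  it is tangent to $Z$. For any tangent vector $w$ to $Z$,
  \[
    \omega_{T^*Y}(\rho_* v_F, \rho_* w) = \omega_{T^*U}(v_F, w) = \dif F(w)
    = \dif f(\rho_* w).
  \]
  Thus $v_F|_Z$ is a $\Gm$-invariant lift of $v_f$.

  Now let $A^\circ$ be an abelian leaf. The function $f|_{A^\circ}$ extends to $A$, hence
  is constant. Since $A^\circ$ is Lagrangian, $v_f$ is tangent to $A^\circ$. The
  restriction of $v_F$ to $\rho^{-1}(A^\circ)$ is therefore a section over $A^\circ$ of
  the middle term of the Atiyah sequence
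  \[
    0 \to \sO_A \to \operatorname{At}(L_A) \to \sT_A \to 0,
  \]
  and it maps to $v_f|_{A^\circ}$. This section extends to $A$. So $v_f|_{A^\circ}$
  extends to an element of the kernel of the connecting homomorphism
  \[
    H^0(A, \sT_A) \to H^1(A, \sO_A).
  \]
  Up to a non-zero constant, this homomorphism is contraction with $c_1(L_A)$. It is
  injective, because $c_1(L_A)$ is represented by a translation invariant K\"ahler form.
  Hence $v_f$ vanishes along $A^\circ$. By density $v_f = 0$, which means that $f$ is
  constant.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nonpos}]
  Let $0 \ne P \in D_j$ with $j \le 0$, and let $n$ be the order of $P$. Write
  $\sigma_n(P) = \eps^a F$ with $F|_Z \ne 0$. The function $F$ has weight $j$, and it is
  homogeneous of degree $n - a$ on the fibres of $T^*U$. By Lemma~\ref{lem:invariant},
  $j = 0$ and $F|_Z$ is a non-zero constant $\gamma$. It follows that $a = n$. Then $F$
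  is pulled back from $U$, so $F = \gamma$. The operator $P - \gamma E^n \in D_0$ has
  order less than $n$, and we conclude by induction.
\end{proof}

\section{Operators of degree one}

We now bound $D(X)$ from below, using a deformation of $(Y, L)$.

\begin{stp}\label{stp:family}
  In addition to Setup~\ref{stp:cone}, let $B$ be a smooth affine variety with a base
  point, let $\cY \to B$ be a smooth morphism of varieties, and let $\sL$ be a line
  bundle on $\cY$. Assume that the fibre of $(\cY, \sL)$ over the base point is $(Y, L)$.
  Let $\cU = \Spec_\cY \bigoplus_{j \in \Z} \sL^j$. We keep the notation $E$ and $\eps$
  for the Euler vector field of $\cU$ and its symbol, and set
  \[
    \wt Z = \{ \eps = 0 \} \subset T^*\cU|_U.
  \]
\end{stp}

Note that $\wt Z$ is the preimage of $Z$ under the surjection $T^*\cU|_U \to T^*U$. Being
a vector bundle over $U$, it is irreducible.

\begin{dfn}\label{dfn:heat}
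  A \emph{heat operator} is a differential operator $\nabla$ on $\cU$, of order $\le 2$
  and of degree zero, for which there exist a vector field $\tau$ on $B$ and a constant
  $c \in \C$ with
  \begin{equation}\label{eq:heat}
    [\nabla, b] = \tau(b)\,(E + c) \qquad \text{for all } b \in H^0(B, \sO_B).
  \end{equation}
  It is \emph{non-degenerate} if $\sigma_2(\nabla)$ does not vanish identically on
  $\wt Z$.
\end{dfn}

\begin{thm}[Operators of degree one]\label{thm:deg one}
  In Setup~\ref{stp:family}, assume that there is a non-degenerate heat operator, and a
  section $s \in H^0(\cY, \sL)$ with $s|_Y \ne 0$. Then $D_1$ has infinite rank as a left
  $\C[E]$-module.
\end{thm}

Call an operator on $\cU$ \emph{vertical} if it commutes with all functions on $B$. The
theorem rests on the following observation.

\begin{lem}[Raising the order]\label{lem:raise}
  Let $\nabla$ be a heat operator, and set $\theta = E + c$. If $P$ is a vertical
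  operator of degree one and order $\le n$, then
  \[
    P^+ := \theta\,[\nabla, P] - \nabla P
  \]
  is a vertical operator of degree one and order $\le n + 2$, and
  \[
    \sigma_{n+2}(P^+) \equiv -\,\sigma_2(\nabla)\,\sigma_n(P) \pmod \eps.
  \]
\end{lem}

\begin{proof}
  Functions on $B$ commute with both $\theta$ and $P$. For such a function $b$, equation
  \eqref{eq:heat} gives
  \[
    [P^+, b] = \theta\,\big[\tau(b)\theta, P\big] - \tau(b)\,\theta P
    = \tau(b)\,\theta\,\big([E, P] - P\big) = 0.
  \]
  So $P^+$ is vertical. It has degree one because $\nabla$ and $\theta$ have degree zero.
  Finally, $[\nabla, P]$ has order $\le n + 1$. Hence $\theta\,[\nabla, P]$ has order
  $\le n + 2$, with symbol divisible by $\eps$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:deg one}]
  View $s$ as a function of weight one on $\cU$. Let $\wt P_0$ be multiplication by $s$,
  and define $\wt P_{k+1} = \wt P_k^+$. By Lemma~\ref{lem:raise}, $\wt P_k$ is vertical
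  of degree one and order $\le 2k$, and
  \[
    \sigma_{2k}(\wt P_k)\big|_{\wt Z} = (-1)^k\, s\, \sigma_2(\nabla)^k\big|_{\wt Z}.
  \]
  This function is non-zero, as $\wt Z$ is irreducible.

  A vertical operator preserves the ideal sheaf of the fibre $U \subset \cU$. Therefore
  $\wt P_k$ induces an operator $P_k \in D_1$ of order $\le 2k$. The pullback of
  $\sigma_{2k}(P_k)$ to $T^*\cU|_U$ is the restriction of $\sigma_{2k}(\wt P_k)$, so
  \begin{equation}\label{eq:nonzero}
    \sigma_{2k}(P_k)|_Z \ne 0.
  \end{equation}

  We claim that the $P_k$ are linearly independent over $\C[E]$. Suppose that
  $\sum_k \phi_k(E) P_k = 0$ is a non-trivial relation. Let $n$ be the maximum of
  $2k + \deg \phi_k$ over all $k$ with $\phi_k \ne 0$, and let $I$ be the set of indices
  where it is attained. Taking symbols of order $n$ yields
  \[
    \sum_{k \in I} \gamma_k\, \eps^{n - 2k}\, \sigma_{2k}(P_k) = 0,
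    \qquad \gamma_k \in \C^*.
  \]
  Put $\ell = \max I$, divide by $\eps^{n - 2\ell}$ and restrict to $Z$. We get
  $\sigma_{2\ell}(P_\ell)|_Z = 0$, contradicting \eqref{eq:nonzero}.
\end{proof}

\section{Proof of Theorem~\ref{thm:quadrics}}\label{sec:quadrics}

Let $X \subset \C^N$ be as in Theorem~\ref{thm:quadrics}, and let $Y \subset \PP^{N-1}$
be the corresponding projective variety. It is smooth and connected of dimension
$m = N - 3 \ge 1$. Being a complete intersection of dimension $\ge 2$ with an isolated
singularity, $X$ is normal. So we are in Setup~\ref{stp:cone}, with $L = \sO_Y(1)$ and
$U = X \setminus \{0\}$. We check the hypotheses of Theorems~\ref{thm:nonpos}
and~\ref{thm:deg one} in turn.

\subsection{The cotangent bundle}

Let $(x, y)$ be the standard coordinates on $T^*\C^N$. The conormal space of $U$ at $x$
is spanned by the vectors $(x_i)_i$ and $(a_i x_i)_i$, and $\eps = \sum x_i y_i$. Set
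\[
  W = \Big\{ (x, y) \in U \times \C^N \;\Big|\; \sum x_i y_i = 0 \Big\}
\]
and
\[
  \Gamma = \left\{ g(z) =
  \begin{pmatrix} u & 0 \\ \alpha + \beta z & u^{-1} \end{pmatrix}
  \;\middle|\; u \in \C^*,\ \alpha, \beta \in \C \right\}.
\]
Let $g \in \Gamma$ act on $W$ by applying the matrix $g(a_i)$ to the column vector
$(x_i, y_i)^t$, for each $i$. Then the natural map $W \to T^*Y$ is a principal
$\Gamma$-bundle.

Put $\Pi(z) = \prod (z - a_i)$. To any $(x, y) \in \C^{2N}$ we attach the polynomial
matrix
\[
  \Phi(z) = \Pi(z) \sum_{i=1}^N \frac{\nu(x_i, y_i)}{z - a_i}
  =: \begin{pmatrix} h(z) & -e(z) \\ f(z) & -h(z) \end{pmatrix},
  \qquad
  \nu(x_i, y_i) = \begin{pmatrix} x_i y_i & -x_i^2 \\ y_i^2 & -x_i y_i \end{pmatrix}.
\]
It is the unique matrix of degree $\le N - 1$ with
$\Phi(a_i) = \Pi'(a_i)\,\nu(x_i, y_i)$ for all $i$. Expanding at $z = \infty$, we see
that $(x, y) \in W$ if and only if $e \ne 0$ and
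\begin{equation}\label{eq:degrees}
  \deg e \le m, \qquad \deg h \le m + 1, \qquad \deg f \le m + 2.
\end{equation}
The last bound is automatic. The bounds \eqref{eq:degrees} say that $\Phi$ is a
homomorphism
\[
  \sE \to \sE(m + 1), \qquad \text{where } \sE = \sO_{\PP^1}(-1) \oplus \sO_{\PP^1}.
\]
We have $\Gamma/\{\pm 1\} = \Aut(\sE)/\C^*$, so conjugation by $\Gamma$ preserves
\eqref{eq:degrees}. As $\nu$ is $SL_2$-equivariant, the action of $g \in \Gamma$ on $W$
replaces $\Phi$ by $g \Phi g^{-1}$.

For $(x, y) \in W$, the polynomial $\det \Phi = ef - h^2$ has degree $\le 2N - 4$ and
vanishes at every $a_i$. Thus $\det \Phi = \Pi Q$ with $\deg Q \le N - 4$. Explicitly,
\begin{equation}\label{eq:Q}
  \frac{Q(z)}{\Pi(z)} = \sum_{i < j} \frac{(x_i y_j - x_j y_i)^2}{(z - a_i)(z - a_j)}.
\end{equation}
The coefficients of $Q$ are $\Gamma$-invariant, so they are functions on $T^*Y$. We write
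$F_Q \subset T^*Y$ for their level sets. Call $Q$ \emph{admissible} if $\deg Q = N - 4$
and $\Pi Q$ has only simple roots. This is a non-empty open condition.

\begin{prp}[Abelian leaves for two quadrics]\label{prp:leaves}
  If $Q$ is admissible, then $F_Q$ is non-empty and each of its connected components is
  an abelian leaf.
\end{prp}

\begin{proof}
  Let $M_Q$ be the space of traceless matrices $\Phi$ satisfying \eqref{eq:degrees} and
  $\det \Phi = \Pi Q$. The equation $\eta^2 = -\Pi Q$ defines a smooth curve $S$ of genus
  $m$ in the total space of $\sO_{\PP^1}(m + 1)$. Let $\gamma \colon S \to \PP^1$ be the
  double cover. By the spectral correspondence \cite[Prop.~3.6]{BNR89}, the functor
  $\gamma_*$ identifies line bundles on $S$ with rank two bundles on $\PP^1$ endowed with
  a traceless $\sO(m+1)$-valued endomorphism of determinant $\Pi Q$.

  A line bundle $\xi$ satisfies $\gamma_* \xi \cong \sE$ if and only if $\deg \xi = m$
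  and $h^0(\xi) = 1$. Let $J^\circ \subset J := \Pic^m(S)$ be the open set defined by
  this condition. By Riemann--Roch, its complement consists of the bundles
  $\omega_S(-\Delta)$ with $\Delta$ effective of degree $m - 2$. So the complement has
  codimension two, or is empty if $m = 1$. The spectral correspondence is compatible with
  base change, and $\Ext^1(\sE, \sE) = 0$. Hence $M_Q$ is the bundle over $J^\circ$ of
  isomorphisms $\gamma_* \xi \cong \sE$ modulo scalars. That is, $M_Q \to J^\circ$ is a
  principal $\Gamma/\{\pm 1\}$-bundle; compare \cite[\S 1]{Bea90}.

  For $\Phi \in M_Q$ we have $e \ne 0$, since $-\Pi Q$ is not a square. Moreover each
  $\Phi(a_i)$ is nilpotent and non-zero, since $a_i$ is a simple root of $\det \Phi$. The
  map $\nu$ is an \'etale double cover from $\C^2 \setminus \{0\}$ onto the set of
  non-zero nilpotent matrices. Therefore the preimage $W_Q \subset W$ of $F_Q$ is a
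  principal $\{\pm 1\}^N$-bundle over $M_Q$. The sign changes commute with $\Gamma$, and
  the simultaneous change of all signs is the element $-1 \in \Gamma$. Dividing by
  $\Gamma$, we obtain a finite \'etale cover
  \[
    F_Q = W_Q/\Gamma \longrightarrow J^\circ
  \]
  of degree $2^{N-1}$. By purity of the branch locus, each connected component $A^\circ$
  of $F_Q$ extends to a connected finite \'etale cover $A \to J$. Then $A$ is an abelian
  variety of dimension $m$, and $A \setminus A^\circ$ has codimension $\ge 2$.

  It remains to show that $A^\circ$ dominates $Y$. The assignment $x \mapsto [e]$ is a
  morphism $Y \to \PP^m$, and the composition $F_Q \to Y \to \PP^m$ factors through
  $J^\circ$. As $A^\circ$ surjects onto $J^\circ$ and $\dim Y = m$, it suffices to see
  that a general polynomial $e$ of degree $m$ occurs in some $\Phi \in M_Q$. Choose $h$
  of degree $< m$ with $h^2 = -\Pi Q$ at the $m$ simple roots of $e$. Then
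  $f = (\Pi Q + h^2)/e$ is a polynomial of degree $m + 2$, and $(e, h, f)$ is the
  required matrix.
\end{proof}

The union of the $F_Q$ with $Q$ admissible is a non-empty open subset of $T^*Y$.
Theorem~\ref{thm:nonpos} now gives parts (\ref{itm:neg}) and (\ref{itm:zero}) of
Theorem~\ref{thm:quadrics}.

\subsection{The heat operator}

We let the coefficient $a_1$ vary. Take $B = \C \setminus \{a_2, \dots, a_N\}$, with
coordinate $t$ and base point $t = a_1$, and set
\[
  q_1 = \sum_{i=1}^N x_i^2, \qquad q_2 = t x_1^2 + \sum_{j=2}^N a_j x_j^2.
\]
These equations define a family $\cY \subset \PP^{N-1} \times B$ which is smooth over
$B$. With $\sL = \sO(1)$ we are in Setup~\ref{stp:family}, and $\cU$ is defined by the
same equations in $(\C^N \setminus \{0\}) \times B$. Consider the following operators on
$\C^N \times B$, where $\partial_i = \partial/\partial x_i$ and
$E = \sum x_i \partial_i$:
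\[
  \Lambda_j = x_1 \partial_j - x_j \partial_1, \qquad
  H = \frac14 \sum_{j=2}^N \frac{\Lambda_j^2}{t - a_j}, \qquad
  \theta = E + \frac N2 - 2, \qquad
  \nabla = \theta\,\partial_t + H.
\]

\begin{prp}[Heat operator for two quadrics]\label{prp:heat}
  The operator $\nabla$ preserves the ideal $(q_1, q_2)$ and induces a non-degenerate
  heat operator on $\cU$.
\end{prp}

\begin{proof}
  We have $\Lambda_j(q_1) = 0$, so $H$ commutes with $q_1$. Furthermore,
  \[
    \Lambda_j(q_2) = 2(a_j - t)\,x_1 x_j, \qquad
    \Lambda_j^2(q_2) = 2(a_j - t)\,(x_1^2 - x_j^2).
  \]
  Use $[\Lambda_j^2, q_2] = 2\Lambda_j(q_2)\Lambda_j + \Lambda_j^2(q_2)$ together with
  \[
    \sum_{j \ge 2} x_j \Lambda_j = x_1 E - q_1 \partial_1, \qquad
    \sum_{j \ge 2} (x_1^2 - x_j^2) = N x_1^2 - q_1.
  \]
  This gives
  \[
    [H, q_2] = -\sum_{j \ge 2} \Big( x_1 x_j \Lambda_j + \tfrac12 (x_1^2 - x_j^2) \Big)
    = -x_1^2 \Big( E + \frac N2 \Big) + q_1 \Big( x_1 \partial_1 + \frac12 \Big).
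  \]
  On the other hand, $\partial_t(q_2) = x_1^2$ and
  $\theta \circ x_1^2 = x_1^2 (E + N/2)$. The terms $\pm x_1^2 (E + N/2)$ cancel, and we
  arrive at the operator identities
  \begin{align*}
    \nabla \circ q_1 &= q_1 \big( (\theta + 2)\partial_t + H \big), \\
    \nabla \circ q_2 &= q_2 \big( (\theta + 2)\partial_t + H \big)
      + q_1 \big( x_1 \partial_1 + \tfrac12 \big).
  \end{align*}
  So $\nabla$ induces an operator on $\cU$. It has order $\le 2$ and degree zero, and it
  satisfies \eqref{eq:heat} with $\tau = \partial_t$ and $c = N/2 - 2$.

  Take any point of $\wt Z$ represented by a covector whose $\C^N$-part is
  $(x, y) \in W$. Since $\eps = 0$ there, the value of $\sigma_2(\nabla)$ is
  \[
    \frac14 \sum_{j \ge 2} \frac{(x_1 y_j - x_j y_1)^2}{a_1 - a_j}
    = \frac{Q(a_1)}{4\,\Pi'(a_1)},
  \]
  as one sees by taking residues at $z = a_1$ in \eqref{eq:Q}. This value is non-zero if
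  $Q$ is admissible, and such points exist by Proposition~\ref{prp:leaves}.
\end{proof}

Theorem~\ref{thm:deg one}, applied with $s = x_1$, gives part (\ref{itm:one}). This
completes the proof of Theorem~\ref{thm:quadrics}. \qed

\section{Proof of Corollary~\ref{cor:local}}

The corollary follows from Theorem~\ref{thm:quadrics} and the next statement.

\begin{prp}[Passing to the analytic type]\label{prp:local}
  In Setup~\ref{stp:cone}, assume that $D(X)$ satisfies
  {\rm(\ref{itm:neg})--(\ref{itm:one})} of Theorem~\ref{thm:quadrics}. Let $V$ be an
  affine variety with a point $v$ such that $\wh\sO_{V,v} \cong \wh\sO_{X,0}$ as
  $\C$-algebras. Then $D(V)$ is not finitely generated, and it contains an infinite
  strictly ascending chain of two-sided ideals.
\end{prp}

\begin{proof}
  By (\ref{itm:neg}), the subspace $\bigoplus_{j \ge 2} D_j$ is a two-sided ideal of
  $D(X)$. By (\ref{itm:zero}), the quotient ring is
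  \[
    \overline D = \C[E] \oplus D_1, \qquad \text{with } D_1 \cdot D_1 = 0.
  \]
  For $P \in D_1$ we have $PE = (E - 1)P$. Consequently every left $\C[E]$-submodule $I$
  of $D_1$ is a two-sided ideal of $\overline D$, and $\C[E] \oplus I$ is a subalgebra.
  By (\ref{itm:one}), $D_1$ is not a finitely generated $\C[E]$-module. So $\overline D$
  has an infinite strictly ascending chain of two-sided ideals, and it is not a finitely
  generated algebra. It therefore suffices to construct a surjective algebra homomorphism
  $D(V) \to \overline D$.

  Identify both complete local rings with $(\wh\sO, \m)$, and let
  $\wh D = \bigcup_n \wh D^{\le n}$ be the ring of differential operators of $\wh\sO$,
  filtered by order. Operators of order $\le n$ are dual to the module of principal parts
  of order $n$, so their formation commutes with localization and completion:
  \[
    \wh\sO \otimes_{\sO(V)} D^{\le n}(V) \;=\; \wh D^{\le n}
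    \;=\; \wh\sO \otimes_R D^{\le n}(X).
  \]
  Since $D^{\le n}(X)$ is a finitely generated graded $R$-module, the right-hand side is
  the product of its graded pieces. Thus $\wh D$ consists of the formal sums
  $\sum_{j \ge 0} P_j$ with $P_j \in D_j$ of bounded order. Truncation to $P_0 + P_1$ is
  a surjective algebra homomorphism $\wh D \to \overline D$, and its kernel contains
  $\m^2 \wh D$. The left-hand side shows that every element of $\wh D$ is congruent
  modulo $\m^2 \wh D$ to an element coming from $D(V)$. Hence the composition
  $D(V) \to \wh D \to \overline D$ is surjective.
\end{proof}

\section{Rings of generalized theta functions}\label{sec:theta}

This section is devoted to Theorem~\ref{thm:theta}. Fix a curve $C$ of genus $g \ge 3$
and an integer $r \ge 2$. Write $M = SU_C(r)$, and let $Y \subset M$ be the locus of
stable bundles.

\subsection{Facts about moduli of bundles}

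We use the following three known results.

\begin{fct}[The moduli space, \cite{DN89, BNR89}]\label{fct:moduli}
  The variety $M$ is normal, projective and Gorenstein, with $\omega_M \cong L^{-2r}$ and
  $H^0(M, L) \ne 0$. As a good quotient of a smooth variety by a reductive group, it has
  rational singularities. The open set $Y$ is smooth, and its complement has codimension
  at least three. \qed
\end{fct}

\begin{fct}[The Hitchin map, \cite{Hit87, BNR89, Fal93}]\label{fct:Hitchin map}
  The Hitchin map
  \[
    T^*Y \to \bigoplus_{i=2}^r H^0(C, \omega_C^i)
  \]
  is dominant. Its general fibre dominates $Y$ and is the complement of a closed subset
  of codimension $\ge 2$ in an abelian variety of dimension $\dim Y$, the Prym variety of
  the spectral curve. \qed
\end{fct}

Choose a family of smooth curves over a smooth affine variety $B$, with fibre $C$ over
the base point, whose Kodaira--Spencer map is an isomorphism. Let $\cY \to B$ be the
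relative moduli space of stable bundles of rank $r$ with trivial determinant, and $\sL$
the relative theta line bundle. After shrinking $B$, we have
$\omega_\cY \cong \sL^{-2r}$. Since $H^1(M, L) = 0$ by Kodaira vanishing, every section
of $L$ extends to a section of $\sL$. Let $\tau$ be a vector field on $B$ that does not
vanish at the base point.

\begin{fct}[The symbol of Hitchin's connection, \cite{Hit90, vGdJ98, BBMP23}]
  \label{fct:symbol}
  We have $H^1(\cY, \sO_\cY) = 0$. Let $G \in H^0(\cY, \Sym^2 \sT_{\cY/B})$ be the
  function on the relative cotangent bundle that sends a Higgs field $\varphi$ to the
  pairing of $\tr \varphi^2$ with the Kodaira--Spencer class of the family of curves in
  the direction $\tau$. Then the contraction of $G$ with $c_1(\sL)$ is a non-zero
  constant multiple of the Kodaira--Spencer class of $\cY \to B$ in the direction $\tau$,
  as elements of $H^1(\cY, \sT_{\cY/B})$. \qed
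\end{fct}

\subsection{Proof of Theorem~\ref{thm:theta}}

By Fact~\ref{fct:moduli}, $M$ is a Fano variety with canonical singularities and
$\omega_M \cong L^{-2r}$. The cone $X$ is therefore Gorenstein and canonical, hence has
rational singularities, see \cite[Sec.~3.1]{Kol13}. We are in Setups~\ref{stp:cone}
and~\ref{stp:family}, and Fact~\ref{fct:Hitchin map} is the hypothesis of
Theorem~\ref{thm:nonpos}. In view of Theorem~\ref{thm:deg one} and
Proposition~\ref{prp:local}, only the following lemma is missing. It assembles Hitchin's
heat operators for all levels into a single operator on $\cU$.

\begin{lem}[Heat operator for moduli spaces]
  There is a non-degenerate heat operator on $\cU$.
\end{lem}

\begin{proof}
  We first construct its symbol. Let $\sA$ be the sheaf on $\cY$ of $\Gm$-invariant
  vector fields on $\cU$, and $\sA' \subset \sA$ the subsheaf of those that annihilate
  $\sO_B$. There are exact sequences
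  \begin{gather*}
    0 \to \sO_\cY \cdot E \to \sA' \to \sT_{\cY/B} \to 0, \\
    0 \to \sA' \xrightarrow{\;\cdot E\;} \Sym^2 \sA' \to \Sym^2 \sT_{\cY/B} \to 0.
  \end{gather*}
  On an affine open cover of $\cY$, choose lifts $G_\alpha \in \Sym^2 \sA'$ of $G$ and
  $\tau_\alpha \in \sA$ of $\tau$, and write
  $G_\alpha - G_\beta = E \cdot u_{\alpha\beta}$. Both $(u_{\alpha\beta})$ and
  $(\tau_\alpha - \tau_\beta)$ are cocycles with values in $\sA'$. Up to non-zero
  constants, their images in $H^1(\cY, \sT_{\cY/B})$ are the contraction of $G$ with
  $c_1(\sL)$ and the Kodaira--Spencer class of $\tau$, respectively. The map
  $H^1(\cY, \sA') \to H^1(\cY, \sT_{\cY/B})$ is injective because
  $H^1(\cY, \sO_\cY) = 0$. By Fact~\ref{fct:symbol}, after multiplying $G$ by a non-zero
  constant we can find $w_\alpha \in \sA'$ with
  \[
    u_{\alpha\beta} + \tau_\alpha - \tau_\beta = w_\alpha - w_\beta.
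  \]
  The local sections
  \[
    \Sigma = G_\alpha + E \cdot (\tau_\alpha - w_\alpha)
  \]
  then glue to an invariant section of $\Sym^2 \sT_\cU$. Let
  $\Sigma^\sharp \colon \Omega^1_\cU \to \sT_\cU$ be the symmetric map with
  $\eta(\Sigma^\sharp \eta) = \Sigma(\eta)$ for all $1$-forms $\eta$. For a function $b$
  on $B$ we have $\Sigma^\sharp(\dif b) = \frac12 \tau(b) E$.

  Since $\omega_\cY \cong \sL^{-2r}$, there is a nowhere vanishing form of top degree on
  $\cU$ which is homogeneous, say of weight $\kappa$. Let $\Div$ be the associated
  divergence, so that $\Div E = \kappa$. Define
  \[
    \nabla \psi = \Div \big( \Sigma^\sharp(\dif \psi) \big), \qquad \psi \in \sO_\cU.
  \]
  This operator has order $\le 2$, degree zero and symbol $\Sigma$. For a function $b$ on
  $B$,
  \begin{align*}
    \nabla(b\psi) - b \nabla \psi
      &= \dif b \big( \Sigma^\sharp(\dif \psi) \big)
         + \Div \big( \tfrac12 \psi\, \tau(b) E \big) \\
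      &= \tfrac12 \tau(b) E\psi + \tfrac12 \tau(b) (E + \kappa)\psi
       = \tau(b) \big( E + \tfrac\kappa2 \big) \psi.
  \end{align*}
  Hence $\nabla$ is a heat operator. The restriction of $\Sigma$ to $\wt Z$ is the
  pullback of the function $G|_{T^*Y}$. The latter is non-zero, because the Hitchin map
  is dominant and $\tau$ has non-zero Kodaira--Spencer class at the base point.
\end{proof}

This finishes the proof of Theorem~\ref{thm:theta}. \qed

\begin{thebibliography}{BEHLV24}

\bibitem[BBMP23]{BBMP23}
T.~Baier, M.~Bolognesi, J.~Martens, and C.~Pauly, \emph{The Hitchin connection in
arbitrary characteristic}, J. Inst. Math. Jussieu \textbf{22} (2023).

\bibitem[Bea90]{Bea90}
A.~Beauville, \emph{Jacobiennes des courbes spectrales et syst\`emes hamiltoniens
compl\`etement int\'egrables}, Acta Math. \textbf{164} (1990), 211--235.

\bibitem[BEHLV24]{BEHLV24}
A.~Beauville, A.~Etesse, A.~H\"oring, J.~Liu, and C.~Voisin, \emph{Symmetric tensors on
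the intersection of two quadrics and Lagrangian fibration}, Moduli \textbf{1} (2024).

\bibitem[BNR89]{BNR89}
A.~Beauville, M.~S. Narasimhan, and S.~Ramanan, \emph{Spectral curves and the generalised
theta divisor}, J. Reine Angew. Math. \textbf{398} (1989), 169--179.

\bibitem[BD]{BD}
A.~Beilinson and V.~Drinfeld, \emph{Quantization of Hitchin's integrable system and Hecke
eigensheaves}, preprint.

\bibitem[BGG72]{BGG72}
I.~N. Bernstein, I.~M. Gelfand, and S.~I. Gelfand, \emph{Differential operators on a
cubic cone}, Russian Math. Surveys \textbf{27} (1972), no.~1, 169--174.

\bibitem[DN89]{DN89}
J.-M. Drezet and M.~S. Narasimhan, \emph{Groupe de Picard des vari\'et\'es de modules de
fibr\'es semi-stables sur les courbes alg\'ebriques}, Invent. Math. \textbf{97} (1989),
53--94.

\bibitem[Fal93]{Fal93}
G.~Faltings, \emph{Stable $G$-bundles and projective connections}, J. Algebraic Geom.
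\textbf{2} (1993), 507--568.

\bibitem[vGdJ98]{vGdJ98}
B.~van Geemen and A.~J. de Jong, \emph{On Hitchin's connection}, J. Amer. Math. Soc.
\textbf{11} (1998), 189--228.

\bibitem[Hit87]{Hit87}
N.~J. Hitchin, \emph{Stable bundles and integrable systems}, Duke Math. J. \textbf{54}
(1987), 91--114.

\bibitem[Hit90]{Hit90}
N.~J. Hitchin, \emph{Flat connections and geometric quantization}, Comm. Math. Phys.
\textbf{131} (1990), 347--380.

\bibitem[Hsi15]{Hsi15}
J.-C. Hsiao, \emph{A remark on bigness of the tangent bundle of a smooth projective
variety and $D$-simplicity of its section rings}, J. Algebra Appl. \textbf{14} (2015).

\bibitem[Kan77]{Kan77}
J.-M. Kantor, \emph{Formes et op\'erateurs diff\'erentiels sur les espaces analytiques
complexes}, M\'em. Soc. Math. France \textbf{53} (1977).

\bibitem[Kol13]{Kol13}
J.~Koll\'ar, \emph{Singularities of the minimal model program}, with a collaboration of
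S.~Kov\'acs, Cambridge Tracts in Math., vol.~200, Cambridge University Press, 2013.

\bibitem[Lev81]{Lev81}
T.~Levasseur, \emph{Anneaux d'op\'erateurs diff\'erentiels}, S\'eminaire d'Alg\`ebre
P.~Dubreil et M.-P.~Malliavin, Lecture Notes in Math., vol.~867, Springer, 1981.

\bibitem[LSS88]{LSS88}
T.~Levasseur, S.~P. Smith, and J.~T. Stafford, \emph{The minimal nilpotent orbit, the
Joseph ideal, and differential operators}, J. Algebra \textbf{116} (1988), 480--501.

\bibitem[LS89]{LS89}
T.~Levasseur and J.~T. Stafford, \emph{Rings of differential operators on classical rings
of invariants}, Mem. Amer. Math. Soc. \textbf{81} (1989), no.~412.

\bibitem[Mal21]{Mal21}
D.~Mallory, \emph{Bigness of the tangent bundle of del Pezzo surfaces and
$D$-simplicity}, Algebra Number Theory \textbf{15} (2021), 2019--2036.

\bibitem[Mus87]{Mus87}
I.~M. Musson, \emph{Rings of differential operators on invariant rings of tori}, Trans.
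Amer. Math. Soc. \textbf{303} (1987), 805--827.

\bibitem[NR87]{NR87}
M.~S. Narasimhan and S.~Ramanan, \emph{$2\theta$-linear systems on abelian varieties},
Vector bundles on algebraic varieties (Bombay, 1984), Oxford University Press, 1987,
415--427.

\bibitem[Vig74]{Vig74}
J.-P. Vigu\'e, \emph{Op\'erateurs diff\'erentiels sur les c\^ones normaux de dimension
$2$}, C. R. Acad. Sci. Paris S\'er. A \textbf{278} (1974), 1047--1050.

\end{thebibliography}

\end{document}
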